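\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bar}{\overline}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
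\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\NBr}{N_{\mathrm{Br}}}
\newcommand{\Nloc}{N_{\mathrm{loc}}}

\begin{document}
\title[Counterexamples to the Hasse principle]{Counterexamples to the Hasse principle\\ in families of twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rationally connected variety or a K3 surface over $\QQ$, with an action of $\mu_d^n$. We obtain an asymptotic formula for the number of twists of $X$, with coefficients of bounded size, that have a Brauer--Manin obstruction to the Hasse principle. This covers every family of torsors under tori over $\GG_m^n$. No explicit description of the Brauer group is required.
\end{abstract}

\maketitle

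\section{Introduction}

How often does the Hasse principle fail in a family of varieties over $\QQ$? Precise answers have been found one family at a time. La Bret\`eche and Browning \cite{BB} obtained an asymptotic formula for the torsors
$$(x^2-ay^2)(z^2-bt^2)(u^2-abw^2)=c.$$
Gvirtz, Loughran and Nakahara \cite{GLN} found the order of magnitude of the number of diagonal K3 surfaces of degree $2$ with a Brauer--Manin obstruction. Santens \cite{Santens} and Shaw \cite{Shaw} proved asymptotic formulae for diagonal quartic surfaces and diagonal del Pezzo surfaces of degree $2$. Each of these works depends on explicit Brauer classes. For general families, Bright \cite{Bright} has given conditions under which the obstruction has density zero.

Each of these four families consists of twists of a single variety, and our purpose is to treat all such families at once. Let $X$ be a smooth, projective, geometrically integral variety over $\QQ$ with an action of $\mu_d^n$. A vector $\ba\in(\QQ^*)^n$ defines a class in $H^1(\QQ,\mu_d^n)$, and hence a twist $X_\ba$. We assume that
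\begin{equation}\label{H}
\Pic\bar X \text{ is torsion-free and the groups } (\Br \bar X_\ba)^{\Gal(\bar\QQ/\QQ)} \text{ have bounded order.}
\end{equation}
This holds if $X$ is rationally connected, since $\Br\bar X$ is then finite. It holds for K3 surfaces by Orr and Skorobogatov \cite[Cor.~C.1]{OS}.

For $P\geq 1$ we consider the vectors $\ba\in\ZZ^n$ with $0<|a_i|\leq P$. Let $\Nloc(P)$ be the number of these for which $X_\ba(\mathbb{A}_\QQ)\neq\emptyset$, and let $\NBr(P)$ be the number for which, in addition, $X_\ba(\mathbb{A}_\QQ)^{\Br}=\emptyset$. We use the full Brauer group, including its transcendental part.

\begin{theorem}\label{main}
Assume \eqref{H}, and that at least one twist $X_\ba$ has a Brauer--Manin obstruction to the Hasse principle. Then there exist $C>0$, rational numbers $\fa>0$ and $\fb$, and an integer $\fc\geq 0$, such that
$$\NBr(P)\sim C\,P^{\fa}(\log P)^{\fb}(\log\log P)^{\fc}\qquad(P\to\infty).$$
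A formula of the same kind holds for $\Nloc(P)$, unless it vanishes identically. In particular, the proportion $\NBr(P)/\Nloc(P)$ has a limit.
\end{theorem}

The exponents are given in \eqref{exponents}. The first is the value of a linear programme. The other two are read off from its optimal face and from Chebotarev densities like those of Loughran and Smeets \cite{LS}. For diagonal quartic surfaces, Santens \cite[\S1.1]{Santens} had proposed an interpretation of this kind.

The theorem applies to all four families above, and turns the order of magnitude in \cite{GLN} into an asymptotic formula. For torsors under tori it counts all failures of the Hasse principle.

\begin{cor}\label{tori}
Let $Y\to\GG_m^n$ be a torsor under a torus defined over $\GG_m^n$. The number of $\ba\in\ZZ^n$ with $0<|a_i|\leq P$ for which $Y_\ba$ violates the Hasse principle is either identically zero or satisfies an asymptotic formula as in Theorem~\ref{main}.
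\end{cor}

To illustrate the computation of exponents, we consider the norm equation
\begin{equation}\label{hasse}
N_{E/\QQ}(x)=c,\qquad E=\QQ[t_1,\dots,t_r]/(t_1^2-a_1,\dots,t_r^2-a_r).
\end{equation}

\begin{theorem}\label{norm}
Let $r\geq2$. The number of vectors $(a_1,\dots,a_r,c)$ of non-zero integers of modulus at most $P$ for which \eqref{hasse} violates the Hasse principle is asymptotic to
$$C_r\,\frac{P^{r+1}}{(\log P)^{\frac{r+3}{2}-2^{-r}}},\qquad C_r>0.$$
\end{theorem}

For $r=2$ the obstruction is essentially the R\'edei symbol, whose distribution was found by Chan, Koymans and Rome \cite{CKR}.

The main difficulty is that the Brauer classes of the $X_\ba$ need not come from the generic fibre. The obstruction to this is a class in degree $3$. When it vanishes, the Brauer--Manin invariant is a sum of local symbols. We then meet sums over linked variables, as in \cite{HB,FI,BB,Santens} and in the work on local solubility in \cite{CKR,KPSS}. When it does not vanish, we show that the invariant depends on the largest prime factor of one variable through a non-trivial projective Galois representation, and this forces cancellation. In both cases the analytic input is a bilinear estimate for Artin characters, modelled on one of Lemke Oliver and Smith \cite{LOS}.

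We do not give $C$ in closed form, nor an error term, and we say nothing about families that are not isotrivial. For general $X$ it remains a conjecture that $\NBr(P)$ counts every failure of the Hasse principle.

\section{The Brauer--Manin obstruction}

We write $G_F$ for the absolute Galois group of $F$, with $G_v=G_{\QQ_v}$, and $\mu$ for the group of all roots of unity. Cochains are continuous, normalised and written additively. We put $e(x)=\exp(2\pi ix)$.

The group $\Delta=\mu_d^n\rtimes G_\QQ$ acts on $\bar X$. Let $F$ be $\QQ$ or $\QQ_v$, and let $\ba\in(F^*)^n$. A choice of $d$th roots of the $a_i$ defines $\phi_\ba:G_F\to\Delta$, and $X_\ba$ is the corresponding form of $X$. By \eqref{H}, there is a Galois number field $K_0\supset\mu_d$ such that $G_{K_0}$ acts trivially on $\Pic\bar X$ and the image of $\Br X_{K_0}\to\Br\bar X$ contains every $(\Br\bar X_\ba)^{G_\QQ}$. As $\ba$ runs over $(\QQ^*)^n$, the group $\Delta_\ba=\phi_\ba(G_\QQ)G_{K_0}$ takes finitely many values. Let $D$ be one of them.

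\begin{lemma}\label{cochains}
There is a finite abelian group $\cB$ with specialisation maps $\cB\to\Br X_\ba/\Br F$, defined when $\phi_\ba(G_F)\subset D$, and bijective when $F=\QQ$ and $\Delta_\ba=D$.

Moreover, there are a dense $D$-stable open set $U\subset\bar X$, a finite \'etale Galois cover $U'\to U$, an extension $D'$ of $D$ by $\Gal(U'/U)$ acting on $U'$, and cochains
$$b_\alpha\in C^2(D',\mu),\qquad c_\alpha\in Z^3(D,\mu),\qquad db_\alpha=c_\alpha\qquad(\alpha\in\cB),$$
with the following property. If $\phi_\ba(G_F)\subset D$, then $\phi_\ba^*c_\alpha=d\epsilon$ for some $\epsilon\in C^2(G_F,\mu)$. For any such $\epsilon$, the cocycle $b_\alpha-\epsilon$ on $D'\times_DG_F$ represents the restriction to $U_\ba$ of an element of $\Br X_\ba$ lying above the specialisation of $\alpha$.
\end{lemma}

\begin{proof}
Let $f:[X/\mu_d^n]\to B\mu_d^n$ be the projection. We view $\tau_{\geq1}Rf_*\GG_m$ as a complex of $\Delta$-modules and put $\cB=H^2(D,\tau_{\geq1}Rf_*\GG_m)$. Since $H^3(F,\mu)=H^3(F,\GG_m)=0$, pulling back by $\phi_\ba$ gives the specialisation map. It sends the exact sequence
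$$0\to H^1(D,\Pic\bar X)\to\cB\to(\Br\bar X)^D\to H^2(D,\Pic\bar X)$$
to the analogous sequence for $X_\ba$. Suppose that $\Delta_\ba=D$. The first terms of both sequences equal $H^1(D/G_{K_0},\Pic\bar X)$, and the third terms agree by the choice of $K_0$. The image of the last arrow vanishes on $G_{K_0}$. A profinite group has no $H^1$ with coefficients in a trivial lattice. Hence this image lies in $H^2(D/G_{K_0},\Pic\bar X)$, which injects into $H^2(\QQ,\Pic\bar X_\ba)$. Thus specialisation is bijective.

Let $E=\bar\QQ(X)$. Let $\widetilde D$ be the group of pairs formed by an element of $D$ and an extension to $\bar E$ of its action on $E$. Restriction to the generic point maps $\cB$ to $H^2$ of the cone of $C^\bullet(D,\bar\QQ^*)\to C^\bullet(\widetilde D,\bar E^*)$, compatibly with specialisation. As $\bar\QQ^*/\mu$ and $\bar E^*/\mu$ are uniquely divisible, both modules may be replaced by $\mu$. This gives the pairs $(b_\alpha,c_\alpha)$. By continuity the $b_\alpha$ factor through $D'=\widetilde D/G_{E'}$ for some finite extension $E'/E$, which we spread out to $U'\to U$. The last assertion follows because $\Br U_\ba$ injects into $\Br F(X_\ba)$.
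\end{proof}

A point of $U_\ba(\QQ_v)$, with a geometric point of $U'$ above it, determines a lift $\phi':G_v\to D'$ of $\phi_\ba$. We call such lifts \emph{soluble}. The value of $b_\alpha-\epsilon$ at the point is $\phi'^*b_\alpha-\epsilon$. Two soluble lifts have a difference in $\cB^\vee=\operatorname{Hom}(\cB,\QQ/\ZZ)$, namely
$$[\phi''-\phi']:\ \alpha\mapsto\inv_v(\phi''^*b_\alpha-\phi'^*b_\alpha).$$
In each translation class of non-empty subsets of $\cB^\vee$ we fix a representative containing $0$, and call it a \emph{shape}. A soluble lift $\phi'$ is \emph{basic} if the set of all the $[\phi''-\phi']$ is a shape. This shape is denoted by $s_v(\ba)$, and two basic lifts differ by an element of its stabiliser.

If $X_\ba(\mathbb{A}_\QQ)\neq\emptyset$, its image in $\cB^\vee$ under the Brauer--Manin pairing is therefore
\begin{equation}\label{omega}
\tau(\ba)+\sum_v s_v(\ba),\qquad\text{where}\quad\langle\alpha,\tau(\ba)\rangle=\sum_v\inv_v(\phi_v'^*b_\alpha-\epsilon)
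\end{equation}
and the $\phi'_v$ are basic. When $\Delta_\ba=D$, there is an obstruction exactly when this set omits $0$.

We now pass to finite groups. Choose a multiple $N_1$ of $2d^n\deg(U'/U)$ such that all the $b_\alpha,c_\alpha$ take values in $\mu_{N_1}$. Let $X'$ be a smooth projective $D'$-equivariant compactification of $U'$. For a large enough Galois number field $K_1\supset K_0(\mu_{N_1})$, the map $D'\to D$ is pulled back from a map of finite groups $\Gamma'\to\Gamma=D/G_{K_1}$. We may assume that the cochains factor through these groups and that $\Gamma'$ acts on a model of $X'$ over $K_1$. We may also assume that, for each $g\in\ker(\Gamma'\to\Gal(K_1/\QQ))$, the geometric components of the fixed locus of $g$ are defined over $K_1$.

Let $S_0$ be a large finite set of places containing $\infty$ and the primes dividing $N_1|\Gamma'|\operatorname{disc}K_1$. We take the same $S_0$ for every $D$. We write $\Fr_p\in G_p$ for a Frobenius element.

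\begin{lemma}\label{tame}
Let $Q$ be a finite group with a homomorphism to $\Gamma$ and a compatible action on $\mu_N$, where $N_1\mid N$. Let $u\in C^2(Q,\mu_N)$ satisfy $du=c_\alpha$. Let $p\notin S_0$ with $p\nmid N$. Let $\phi:G_p\to Q$ induce the natural actions on $K_1$ and $\mu_N$, and send inertia to a group of order dividing $N$. Let $\iota$ be a generator of tame inertia that multiplies $p^{1/N}$ by $e(1/N)$.

Then the existence of a soluble lift, the shape, and the set of numbers $\inv_p(\phi'^*b_\alpha-\phi^*u)$ with $\phi'$ basic, depend only on $\phi(\iota)$, $\phi(\Fr_p)$ and $p$ modulo $N^2$.
\end{lemma}

\begin{proof}
A lift $\phi':G_p\to\Gamma'$ is tame. It amounts to a pair $(g,\sigma)=(\phi'(\iota),\phi'(\Fr_p))$ with prescribed image in $\Gamma^2$ and $\sigma g\sigma^{-1}=g^p$. Let $E/\QQ_p$ be the extension that it cuts out. The lift is soluble if and only if the smooth model of $X'$ has a $\Gal(E/\QQ_p)$-equivariant $\mathcal O_E$-point. Since $p\nmid|\Gamma'|$, every equivariant point over the residue field lifts to such a point. The equivariant points over the residue field are the $\FF_p$-points of a form of the fixed locus of $g$. This locus is smooth, so for $S_0$ large the Lang--Weil estimate shows that $\phi'$ is soluble if and only if $\sigma$ preserves one of its components.

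It remains to compute invariants of pull-backs of fixed cocycles. These are $b_\alpha-u$ on $\Gamma'\times_\Gamma Q$, and the differences of the two pull-backs of each $b_{\alpha'}$ to $\Gamma'\times_\Gamma\Gamma'$. In the extension by $\mu_N$ defined by such a cocycle, choose lifts $\tilde g,\tilde\sigma$ of the images of $\iota,\Fr_p$. The element $\tilde\sigma\tilde g\tilde\sigma^{-1}\tilde g^{-p}\in\mu_N$ is independent of these lifts and additive in the cohomology class. It equals $e(\pm p\inv_p)$, with a universal sign, as one checks on the cyclic algebra attached to $p$ and the unramified extension of degree $N$. Since $\tilde g^{N^2}=1$, the lemma follows.
\end{proof}

Inner automorphisms act trivially on the classes of these cocycles. So at any place, the shape and the invariants are unchanged when $\phi$ is conjugated by an element acting trivially on $K_1$ and $\mu_N$. We also note that finitely many classes of degree at least $2$ on a finite group, with finite coefficients, vanish on some finite group surjecting onto it. Indeed, they vanish on a free profinite group.

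\begin{lemma}\label{good}
Let $p\notin S_0$ and $\ba\in(\QQ_p^*)^n$, with $\phi_\ba(G_p)\subset D$. Suppose that $\phi_\ba:G_p\to\Gamma$ is unramified, and that $\epsilon$ is unramified and of order prime to $p$. Then soluble lifts exist, and $\inv_p(\phi'^*b_\alpha-\epsilon)=0$ for all of them.
\end{lemma}

\begin{proof}
Choose a finite group $Q$ surjecting onto $\Gamma$ on which $c_\alpha=du$, with $u$ valued in $\mu_{N_1}$. Use a fixed set-theoretic section to lift $\phi_\ba$ to an unramified $\phi:G_p\to Q$. The cocycle $\epsilon-\phi^*u$ is unramified, so has invariant $0$. By Lemma~\ref{tame}, the truth of the assertion depends only on the image of $\Fr_p$ in $D/G_K$, where $K=K_1(\mu_{N_1^2})$.

There is $\ba'\in(\QQ^*)^n$ such that $\phi_{\ba'}$ maps onto $D/G_K$: start from a vector with $\Delta_{\ba'}=D$ and insert large primes whose inertia groups generate $D\cap\mu_d^n$. The assertion holds for $X_{\ba'}$ at almost all primes, and we conclude by Chebotarev's theorem.
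\end{proof}

We shall divide the vectors $\ba$ into families
$$\ba=\ba^*m_1^{\lambda_1}\cdots m_k^{\lambda_k},$$
where $\ba^*\in(\QQ^*)^n$ and $\lambda_i\in\ZZ^n$ are fixed, and $m^\lambda$ is the vector of powers of $m$ with exponents $\lambda$. We assume that $D$ contains $\phi_{\ba^*}(G_\QQ)$ and the groups $\mu_d^{\lambda_i}$. Let $S$ be a finite set containing $S_0$ and the primes occurring in $\ba^*$. Put $\ZZ_S=\prod_{p\in S}\ZZ_p$, let $\mu_S$ be the $S$-primary part of $\mu$, and let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$. The family defines a homomorphism
$$\Pi=\ZZ_S(1)^k\rtimes G_S\longrightarrow\Gamma.$$
The group $\Pi$ is the inverse limit of the groups $\Pi(N,K)=\mu_N^k\rtimes\Gal(K/\QQ)$. Here $N$ is a multiple of $N_1$ composed of primes in $S$, and $K\supset K_1(\mu_N)$ is unramified outside $S$. A choice of roots of the $m_i$ gives $\phi_\m:G_\QQ\to\Pi$.

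Some of the $m_i$ are declared to be \emph{prime variables}. Let $\cM$ be the set of $\m\in\ZZ_{>1}^k$ such that $m_1\cdots m_k$ is square-free and prime to $S$, and the prime variables are prime. A \emph{Frobenian weight} (compare \cite{LM}) is a function on $\cM$ of the form
\begin{equation}\label{weight}
W(\m)=w(\m)\prod_{i=1}^k\prod_{p\mid m_i}g_i(\phi_\m(\Fr_p)),\qquad |w|,|g_i|\leq1.
\end{equation}
Here $w$ is periodic modulo an integer $q$ composed of primes in $S$, and $g_i$ is a class function on some $\Pi(N,K)$, invariant under the $i$th copy of $\mu_N$.

Fix shapes $s_v$ for $v\in S$ and $s_i$ for $1\leq i\leq k$. Let $Z(\m)$ be the indicator function of the conditions that $s_v(\ba)=s_v$ for $v\in S$ and $s_p(\ba)=s_i$ for $p\mid m_i$. These include local solubility. Let $H\subset\cB^\vee$ be a subgroup containing the stabilisers of all these shapes. When $Z(\m)=1$, the element $\tau(\m)=\tau(\ba)$ is well defined modulo $H$. We call $\alpha\in\cB$ \emph{uniform} if $c_\alpha$ vanishes in $H^3(\Pi,\mu_S)$.

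\begin{lemma}\label{uniform}
The function $Z$ is a Frobenian weight. So is $Z(\m)e(\langle\alpha,\tau(\m)\rangle)$ for every uniform $\alpha\in H^\perp$.
\end{lemma}

\begin{proof}
Write $c_\alpha=du$ on some $\Pi(N,K)$ with $K\supset\mu_{N^2}$, and take $\epsilon=\phi_\m^*u$ in \eqref{omega}. The term at $v\in S$ depends only on $\m$ modulo $N$th powers in $\QQ_v$. The primes $p\notin S$ not dividing any $m_i$ contribute nothing, by Lemma~\ref{good}. For $p\mid m_i$, Lemma~\ref{tame} shows that the term is a function of $\phi_\m(\Fr_p)$. It does not depend on the choice of roots, of the place above $p$, or of $\Fr_p$. This gives the required invariance.
\end{proof}

Let $z_i$ be the indicator functions that play the role of $g_i$ for $Z$. Put $\theta_i=0$ for prime variables. For the others, let $\theta_i\in\QQ$ be the mean of $z_i$, which we assume to be positive. For $M_i\geq2$ we set
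$$\cV(\M)=\prod_{i}M_i(\log M_i)^{\theta_i-1},\quad L=\log P,\quad P_0=\exp((\log L)^3),\quad P_1=\exp((\log L)^5).$$
A sum over $\m\leq\M$ runs over the $\m\in\cM$ with $m_i\leq M_i$ for all $i$.

\begin{prop}\label{boxes}
\textup{(i)} Let $M_i\leq P$, and let $M'$ be the maximum of $2$ and those $M_i$ that are less than $P_1$. For every $\ve>0$ we have
$\sum_{\m\leq\M}Z(\m)\ll_\ve\cV(\M)(\log M')^\ve$.

\textup{(ii)} Suppose that $Z(\m^0)=1$, where the non-prime variables of $\m^0$ are allowed to equal $1$. Let $N(\M)$ be the number of $\m\leq\M$ with $Z(\m)=1$ and $\tau(\m)\equiv\tau(\m^0)$ modulo $H$. There is $C>0$ such that $N(\M)\sim C\cV(\M)$ as $P\to\infty$, uniformly for $P_1\leq M_i\leq P$.
\end{prop}

We prove (i) in \S\ref{s:lemmas}. For (ii), orthogonality gives
\begin{equation}\label{split}
N(\M)=\frac1{|H^\perp|}\sum_{\alpha\in H^\perp}\sum_{\m\leq\M}Z(\m)\,e(\langle\alpha,\tau(\m)-\tau(\m^0)\rangle)=N_1(\M)+N_2(\M),
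\end{equation}
where $N_1(\M)$ is the contribution of the uniform $\alpha$ and $N_2(\M)$ is that of the others.

\section{Technical lemmas}\label{s:lemmas}

Fix a number field $F$ and constants $A,C\geq2$ and $\eta>0$. We consider irreducible Artin representations $\rho$ of $G_F$ with supersolvable image, dimension at most $C$, and conductor of norm $q_\rho\leq P^C$. Let $\chi_\rho(\fp)$ be the trace of Frobenius, or $0$ if $\fp$ is ramified, and put $\Theta_\rho(x)=\sum_{N\fp\leq x}\chi_\rho(\fp)$. The proof of the next result follows the method of \cite[\S5]{LOS}. We include it since the images of our representations have unbounded order.

\begin{lemma}\label{sparse}
There is a real Dirichlet character $\chi_P$ with the following properties. It is either trivial, or its conductor is at most $L^{O(1)}$ and tends to infinity with $P$.

\textup{(i)} If $\rho$ is the restriction of $\chi\in\{1,\chi_P\}$, then $\Theta_\rho(x)=\sum_{p\leq x}\chi(p)+O(xL^{-A})$ for $P_0\leq x\leq P$.

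\textup{(ii)} Call any other $\rho$ \emph{bad} if $|\Theta_\rho(x)|>x(\log xP)^{-A}$ for some $x\geq P_0$. Then
$\sum_{\rho\text{ bad}}q_\rho^{-\eta}\ll L^{-A}$.

\textup{(iii)} If $\rho\neq1$, then $|\sum_{N\fp\leq x}\chi_\rho(\fp)/N\fp|\leq\ve\log q_\rho+O_\ve(1)$ for all $x$.

\noindent The same $\chi_P$ may be used for finitely many fields $F$.
\end{lemma}

\begin{proof}
Supersolvable groups are monomial, so $L(s,\rho)$ is a Hecke $L$-function of a field of bounded degree. For $\rho\neq1$, the prime number theorem \cite[Thms.~5.13 and 5.35]{IK} gives
\begin{equation}\label{pnt}
\Theta_\rho(x)=-\operatorname{Li}(x^\beta)+O\Big(x(\log xq_\rho)^4\exp\Big(-\frac{c\log x}{\sqrt{\log x}+\log q_\rho}\Big)\Big).
\end{equation}
The first term occurs only if the Hecke character is quadratic and has an exceptional zero $\beta$. In that case $\rho$ factors through a normal field $E$ of bounded degree and discriminant $\ll q_\rho^{O(1)}$. After decreasing $c$, we may assume that $\beta$ is a simple zero of $\zeta_E$. By Stark \cite[Thm.~3 and its proof]{Stark}, there is a real Dirichlet character $\chi$ such that the order at $\beta$ of the $L$-function of any representation of $\Gal(E/\QQ)$ is the multiplicity of $\chi$ in it. Thus $L(\beta,\chi)=0$ and $\rho$ is the restriction of $\chi$.

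Siegel's theorem now gives $\Theta_\rho(x)\ll x(\log x)^{-A-1}$ for $x\geq\exp(q_\rho^\ve)$, whence (iii). Let $B$ be large. By the Landau--Page theorem, at most one primitive real character of conductor $L^{O(B)}$ has a zero $\beta>1-c'/\log L$, for a suitable $c'>0$. This is $\chi_P$, and we put $\chi_P=1$ if there is none. Then (i) follows from \eqref{pnt} and the prime ideal theorem. Using \eqref{pnt} for $x\leq P$ and Siegel's theorem for $x>P$, we see that a representation which is bad at $x$ has $q_\rho>(\log xP)^B$.

We claim that $O(L^{B_0}Q^{\eta/2})$ representations with $q_\rho\leq Q\leq P^C$ satisfy $|\Theta_\rho(x)|>x(2L)^{-A}$ for some $x\in[P_0,P]$, where $B_0$ is independent of $B$. Applying this with $P,P^2,P^4,\dots$ and summing over dyadic $Q$ gives (ii), once $B$ is large enough.

Put $T=L^{A+3}$ and cut $[1,P]$ into $O(LT)$ intervals $(y,y+y/T]$. For each $\rho$ in the claim, $\gg L^3$ of these intervals have $y\geq P_0/T$ and contribute more than $y/T^2$ in modulus to $\Theta_\rho$. Select such intervals one by one, until the product $Y$ of their left endpoints exceeds $Q^{B_2}$, for a constant $B_2$ chosen below. If $j$ intervals are selected, then $j\ll1+\log Q/\log P_0$, so that $L^{O(j)}\ll L^{O(1)}Q^{\eta/2}$. There are $L^{O(j)}$ possible selections. It therefore suffices to show that each arises from $R\leq L^{O(j)}$ representations.

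Extend $\chi_\rho$ multiplicatively to square-free ideals, and by $0$ to other ideals. If $\rho\neq\rho'$, then $L(s,\rho\otimes\bar\rho')$ is a product of entire Hecke $L$-functions. It differs from $\sum\chi_\rho(\fn)\bar{\chi_{\rho'}(\fn)}N\fn^{-s}$ by a factor that is holomorphic and $\ll Q^{O(1)}$ for $\Re s\geq3/4$. Perron's formula and the convexity bound give
$$\sum_{N\fn\leq2Y}\chi_\rho(\fn)\bar{\chi_{\rho'}(\fn)}\ll Q^{B_1}Y^{1-\delta}$$
for some $B_1,\delta>0$. For $\rho=\rho'$ this sum is $\ll YL^{O(1)}$. On the other hand, the sum of $\chi_\rho$ over products of one prime from each selected interval has modulus at least $YT^{-2j}$. The Hal\'asz--Bombieri form of Bessel's inequality yields
$$RY^2T^{-4j}\ll Y\big(YL^{O(1)}+RQ^{B_1}Y^{1-\delta}\big).$$
Take $B_2=2B_1/\delta$. Then $Q^{B_1}Y^{-\delta}\leq Y^{-\delta/2}\leq(P_0/T)^{-j\delta/2}=o(T^{-4j})$. Hence $R\ll T^{4j}L^{O(1)}$, as required.
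\end{proof}

Fix $\Pi(N,K)$. We say that an Artin representation $V$ of $G_\QQ$ is \emph{attached} to $\m$ if the following conditions hold.
\begin{itemize}
\item Its dimension and its conductor exponents at $S$ are $O(1)$.
\item It is tame outside $S$, and unramified outside $S$ and the divisors of $m_1\cdots m_k$.
\item The kernel of $\phi_\m:G_\QQ\to\Pi(N,K)$ acts by scalars.
\end{itemize}
If $K/F$ is cyclic then $\mu_N^k\rtimes\Gal(K/F)$ is supersolvable, and so is the image of $G_F$ acting on $V$. By Artin's induction theorem, the trivial character of $\Gal(K/\QQ)$ is a linear combination of characters induced from characters $\psi$ of such cyclic groups. Hence $\sum_{p\leq x}\operatorname{tr}V(\Fr_p)$ is, up to $O(\sqrt x+L)$, a bounded combination of the $\Theta_\rho(x)$, where $\rho$ runs over the constituents of the $V|_{G_F}\otimes\psi$. By Frobenius reciprocity, the restrictions of $\chi\in\{1,\chi_P\}$ have total coefficient equal to the multiplicity of $\chi$ in $V$.

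For such a $\rho$, let $E_\rho$ be the product of the primes outside $S$ above which it ramifies. Then $E_\rho\mid m_1\cdots m_k$ and $q_\rho\ll E_\rho^{O(1)}$. The bad representations arising in this way therefore satisfy
\begin{equation}\label{badsum}
\sum_\rho E_\rho^{-1/2}\ll L^{-A}.
\end{equation}

Now let $2\leq M_i\leq P$. Let $I=\{i:M_i\geq P_1\}$ and let $J$ be its complement. Write $\pi_i$ for the largest prime factor of $m_i$. We call $\m$ \emph{ordinary} if $\pi_i>P_0$ for every $i\in I$. The bound $\Psi(x,y)\ll x\exp(-\log x/2\log y)$ for friable integers \cite[Ch.~III.5]{Ten} shows that only $O(M_1\cdots M_kL^{-A})$ vectors $\m\leq\M$ are not ordinary. We call a quantity of this size \emph{negligible}.

\begin{cor}\label{cancel}
Let $i\in I$, and let $\m'$ be obtained from $\m$ by removing $\pi_i$. For each $\m'$, let $f_{\m'}$ be a linear combination of traces of representations attached to $\m'$, none of which contains $1$ or $\chi_P$. Assume that the sum of the moduli of the coefficients is $\ll C^{\omega(m'_1\cdots m'_k)}$. Then the sum of $f_{\m'}(\Fr_{\pi_i})$ over ordinary $\m\leq\M$ is negligible.
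\end{cor}

\begin{proof}
We use Lemma~\ref{sparse} with a larger exponent $A'$. For fixed $\m'$, the prime $\pi_i$ runs over an interval inside $[P_0,M_i/m_i']$, with $O(L)$ exceptions. The sum over $\pi_i$ is $\ll C^{\omega(m'_1\cdots m'_k)}L^{-A'}M_i/m_i'$, unless $m'_1\cdots m'_k$ is divisible by $E_\rho$ for a bad $\rho$. The sum of $C^{\omega(m'_1\cdots m'_k)}M_i/m'_i$ over all $\m'$ is $\ll M_1\cdots M_kL^{O(1)}$. Imposing divisibility by $E_\rho$ saves a factor $\gg E_\rho^{1/2}$, and we conclude by \eqref{badsum}.
\end{proof}

The next lemma removes the interaction between the large variables. Let $\sgn_j$ be the quadratic character of $\Pi(N,K)$ with $\sgn_j(\phi_\m(\Fr_p))=(\frac{m_j}{p})$. Let $\beta$ run over the symmetric $k\times k$ matrices over $\FF_2$ that vanish on the diagonal and on $J\times J$. Given $W$ as in \eqref{weight}, we define $W_\beta$ by two changes. We multiply $w(\m)$ by the product of Hilbert symbols $\prod_{i<j}(m_i,m_j)_2^{\beta_{ij}}$, and we replace $g_i$ by the average of $g_i\prod_j\sgn_j^{\beta_{ij}}$ over cosets of $\mu_N^I$. We define $\bar W$ by taking $w=1$ and replacing $g_i$ by the corresponding average of $|g_i|$. Thus $|W_\beta|\leq\bar W$. Let $E_P$ be the product of the primes outside $S$ dividing the conductor of $\chi_P$.

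\begin{lemma}\label{average}
For every Frobenian weight $W$ we have
$$\sum_{\m\leq\M}W(\m)=\sum_\beta\sum_{\m\leq\M}W_\beta(\m)+O\Big(\sum_{\substack{\m\leq\M\\E_P\mid m_1\cdots m_k}}\bar W(\m)\Big)+O(M_1\cdots M_kL^{-A}).$$
The first error term is absent if $\chi_P=1$.
\end{lemma}

\begin{proof}
We may restrict to ordinary $\m$. Take $i\in I$. The factor of $W$ at a prime $p\neq\pi_i$ is a combination of at most $N$ characters of $\pi_i$ modulo $p$. Averaging all the $g_j$ over the squares in the $i$th copy of $\mu_N$ removes exactly the terms in which one of these characters has order greater than $2$.

Inertia at $p\notin S$ maps into $\mu_N^k$, on which complex conjugation acts by inversion. So a Dirichlet character that factors through $\phi_{\m'}$ has order at most $2$ on this inertia group. The terms removed therefore contain neither $1$ nor $\chi_P$, and are negligible by Corollary~\ref{cancel}. Treating each $i\in I$ in turn, we may assume that
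$$g_j=\sum_{\xi\in\FF_2^I}g_{j,\xi}\prod_{i\in I}\sgn_i^{\xi_i},$$
where $g_{j,\xi}$ is invariant under $\mu_N^I$, and $\xi_j=0$ if $j\in I$.

Expand $W(\m)$ accordingly, attaching a label $\xi_p\in\FF_2^I$ to every $p\mid m_1\cdots m_k$. Each term is at most $\bar W(\m)$ in modulus. Let $K_J$ be the field generated over $K$ by the $N$th roots of the $m_j$ with $j\in J$. As a function of $\pi_i$, a term is the product of a class function on $\Gal(K_J/\QQ)$, a function periodic modulo $q$, and a quadratic character. This character is ramified at $p\mid m_j$ exactly when $t_i(p)=1$, where
$$t_i(p)=\xi_{p,i}+\xi_{\pi_i,j}\quad(j\in I),\qquad t_i(p)=\xi_{p,i}\quad(j\in J).$$
The inertia group of $K_J$ at $p\mid m_j$ is trivial for $j\in I$, and depends only on $j$ for $j\in J$. Thus the trivial representation can occur only if $t_i(p)$ vanishes for $j\in I$ and depends only on $j$ for $j\in J$. A non-trivial $\chi_P$ can occur only if $E_P\mid m_1\cdots m_k$ and the same holds for $t_i(p)+\mathbf{1}_{p\mid E_P}$. These conditions do not involve the values of the primes $\pi_j$, since $E_P<P_0$. We sort the terms by the first $i$ for which both conditions fail, and discard them using Corollary~\ref{cancel}.

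For each $\m$ there remain $O(1)$ terms. Those that require the second condition give the first error term. The others are exactly the terms with $\xi_{p,i}=\beta_{ij}$ for all $p\mid m_j$, for some $\beta$. Such a term equals $W_\beta(\m)$, by quadratic reciprocity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{boxes}\textup{(i)}]
We prove the bound for every non-negative Frobenian weight, with $\theta_i$ the mean of $g_i$ for non-prime variables, by induction on $k$. We may take $P=\max M_i$ large, so that $I\neq\emptyset$. By Lemma~\ref{average} it suffices to treat $\bar W$.

Fix $\m_J$. The sum over a prime variable $m_i$ with $i\in I$ is $\ll M_i/\log M_i$. For the other $i\in I$, the standard bound for non-negative multiplicative functions \cite[Ch.~III.3]{Ten} gives
$$\frac{M_i}{\log M_i}\exp\Big(\sum_{p\leq M_i}\frac{\bar g_i(\phi_{\m_J}(\Fr_p))}{p}\Big),$$
where $\bar g_i$ is the averaged function and $p$ is unramified in $K_J$. Since each $m_j>1$, the map $\phi_{\m_J}$ is onto $\mu_N^J\rtimes\Gal(K/\QQ)$. So the trivial representation contributes $\theta_i\log\log M_i+O(1)$ to the sum over $p$.

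For the other representations we use Lemma~\ref{sparse}, with $M'$ in place of $P$. The restriction of $\chi_{M'}$ contributes $O(\ve\log\log M'+1)$, by (iii). So do the primes dividing $\m_J$ and, by partial summation, the representations that are not bad. A bad $\rho$ contributes at most $\ve\log q_\rho+O(1)$. Hence the sum over $\m_I$ is
$$\ll(\log M')^{O(\ve)}\Big(1+\sum_{\substack{\rho\text{ bad}\\E_\rho\mid\prod_{j\in J}m_j}}E_\rho^{1/4}\Big)\prod_{i\in I}M_i(\log M_i)^{\theta_i-1}.$$
By \eqref{badsum}, the sum over $\rho$ has mean $O((\log M')^{-A})$ as $\m_J$ varies. The factors of $\bar W$ at the primes dividing $\m_J$ form a Frobenian weight in fewer variables, with the same means. The induction hypothesis completes the proof.
\end{proof}

\section{Study of $N_1(\M)$}\label{s:N1}

In this section and the next we assume that $P_1\leq M_i\leq P$ for all $i$. Let $f(p)$ be a class function of $\Fr_p\in\Gal(K/\QQ)$ with mean $\kappa$ and $|f|\leq1$, and put $f(p)=0$ for $p\in S$. The Selberg--Delange method (see \cite[\S2]{LM}) gives
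\begin{equation}\label{SD}
\sum_{\substack{m\leq x\\m\text{ square-free}}}\prod_{p\mid m}f(p)=c_fx(\log x)^{\kappa-1}+O\big(x(\log x)^{\Re\kappa-2}\big),
\end{equation}
with $c_f>0$ if $f\geq0$ and $\kappa>0$.

Let $f_1,\dots,f_k$ be such functions, with means $\kappa_i$, and suppose that $|\kappa_i|\leq\theta_i$ for the non-prime variables. Then
\begin{equation}\label{multi}
\sum_{\m\leq\M}\prod_i\prod_{p\mid m_i}f_i(p)=(c+o(1))\cV(\M).
\end{equation}
Indeed, Chebotarev's theorem handles the prime variables, whose coprimality with the other variables can be ignored. Coprimality of the non-prime variables amounts to convolution with a multiplicative function $h$ such that $\sum|h(\mathbf{n})|\prod n_i^{-2/3}<\infty$. So \eqref{multi} follows from \eqref{SD} by dominated convergence. We have $c=0$ if $\kappa_i\neq\theta_i$ for some non-prime variable. We have $c>0$ if there is no such variable, all $f_i\geq0$ and all $\kappa_i>0$, since the convolution then contributes a convergent Euler product with positive factors.

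Let $\alpha$ be uniform. By Lemma~\ref{uniform}, the inner sum in \eqref{split} is that of a Frobenian weight $W$ with $|g_i|=z_i$. We apply Lemma~\ref{average} with $J=\emptyset$. Its first error term is $\ll E_P^{-1/2}\cV(\M)=o(\cV(\M))$. We may assume that $8\mid q$ and $\mu_q\subset K$. Expanding the periodic factor of $W_\beta$ in Dirichlet characters $\chi=(\chi_1,\dots,\chi_k)$ modulo $q$ gives finitely many sums of the form \eqref{multi}. Therefore
\begin{equation}\label{N1}
N_1(\M)=(C+o(1))\cV(\M)
\end{equation}
for some constant $C$.

In \S\ref{s:N2} we show that $N_2(\M)$ is negligible, and that this remains true if $Z$ is replaced by a smaller Frobenian indicator function. Granting this, we prove that $C>0$ by counting a subset. For the non-prime variables we require $m_i^0\mid m_i$, and we absorb $m_i^0$ into $\ba^*$ and its prime factors into $S$. The $\theta_i$ are unchanged. We may thus assume that $m_i^0=1$ for all non-prime variables.

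Choose $N$, $K$ and $q$ suitable for every uniform $\alpha$, with $8\mid q$ and $\mu_q\subset K$. We shrink $Z$ by imposing $\m\equiv\m^0$ modulo $q$. For each prime variable we also require $\phi_\m(\Fr_{m_i})$ to be conjugate to $\phi_{\m^0}(\Fr_{m_i^0})$, modulo the $i$th copy of $\mu_N$. In $\langle\alpha,\tau(\m)-\tau(\m^0)\rangle$, the terms at $S$ and at the prime variables now cancel. Moreover, reciprocity gives
$$\prod_{i<j}(m_i,m_j)_2^{\beta_{ij}}=\prod_{i<j}(m^0_i,m^0_j)_2^{\beta_{ij}}=\prod_{m_i^0>1}\ \prod_{j\neq i}\Big(\frac{m_j^0}{m_i^0}\Big)^{\beta_{ij}},$$
which cancels the signs that $W_\beta$ carries at the prime variables. Finally, $\chi_i(m_i)=\chi_i(m_i^0)$ for these variables.

It follows that, up to $o(\cV(\M))$, the new $N_1(\M)$ is a fixed positive multiple of a sum over $(\alpha,\beta,\chi)$ of expressions \eqref{multi}. In each of them $f_i$ is the average over $\mu_N^k$ of $z_i\gamma_i$, where $|\gamma_i|=1$, and $\gamma_i=1$ for prime variables. If some $\gamma_i$ is not identically $1$ on the support of $z_i$, then $\kappa_i\neq\theta_i$ and the expression is $o(\cV(\M))$. Otherwise it equals the expression for the trivial triple, which is $\gg\cV(\M)$. Hence $C>0$.

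\section{Study of $N_2(\M)$}\label{s:N2}

Let $\alpha\in H^\perp$ be non-uniform. We shall show that the sum of $Z(\m)e(\langle\alpha,\tau(\m)\rangle)$ over $\m\leq\M$ is negligible.

For a finite set $\Sigma\supset S$ we have
\begin{equation}\label{H3}
H^3(G_\Sigma,\mu_S)=H^3(\RR,\mu_S)=0,
\end{equation}
by \cite[(8.6.10)]{NSW}. Separating the $i$th coordinate, write $\Pi=\ZZ_S(1)\rtimes\Pi_i$, and let $\kappa_i:\Pi\to\ZZ_S(1)$ be the coordinate cocycle. The Hochschild--Serre spectral sequence gives
$$H^3(\Pi,\mu_S)=H^3(\Pi_i,\mu_S)\oplus\big(\kappa_i\cup H^2(\Pi_i,(\QQ/\ZZ)_S)\big),$$
where $(\QQ/\ZZ)_S$ is the $S$-primary part of $\QQ/\ZZ$. If the second component of $c_\alpha$ vanished for every $i$, then $c_\alpha$ would come from $G_S$, and so vanish by \eqref{H3}. We may therefore suppose that this component is non-zero for $i=1$. On a suitable group $\Pi(N,K)=\mu_N\rtimes Q$ we then have
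$$c_\alpha=\kappa_1\cup r+c'+du,$$
where $r\in Z^2(Q,N^{-1}\ZZ/\ZZ)$, $c'\in Z^3(Q,\mu_N)$ and $u\in C^2(\Pi(N,K),\mu_N)$. The class of $r$ in $H^2(Q,\QQ/\ZZ)$ is non-zero, and remains so when $N$ and $K$ are enlarged.

Write $m_1=m_1'\pi$ with $\pi=\pi_1$, and fix $\m'=(m_1',m_2,\dots,m_k)$. Let $\Sigma$ consist of $S$ and the primes dividing $m_2\cdots m_k$. Then $(m_2,\dots,m_k)$ defines $\phi:G_\Sigma\to Q$. By \eqref{H3} we have $\phi^*c'=d\eta$ for some $\eta\in C^2(G_\Sigma,\mu_S)$.

Tate's theorem that $H^2(\QQ,\QQ/\ZZ)=0$ \cite[\S6]{Serre} gives $\psi\in C^1(G_\QQ,(\QQ/\ZZ)_S)$ with $d\psi=\phi^*r$. For each $p\in S$ choose a local primitive of $\phi^*r$ depending only on $\phi|_{G_p}$, and for each $p\notin\Sigma$ choose an unramified one. After adding a Dirichlet character to $\psi$, we may assume that it agrees with these primitives on inertia. Then $\psi$ is unramified outside $\Sigma$ and tame outside $S$, and its ramification at $S$ is bounded independently of $\m'$. In \eqref{omega} we take
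$$\epsilon=-\phi_\m^*\kappa_1\cup\psi+\eta+\phi_\m^*u.$$
Put $f_v=e(\inv_v(\phi_v'^*b_\alpha-\epsilon))$ if the shape at $v$ is the prescribed one, and $f_v=0$ otherwise. By Lemma~\ref{good}, we have $f_p=1$ if $p\notin\Sigma$ and $p\nmid m_1$.

\medskip

Suppose first that $v\in\Sigma$ or $v\mid m_1'$. The cochain $\epsilon$ is pulled back from a primitive of $c_\alpha$ on $\ZZ_S(1)\rtimes G_\QQ$ that is independent of $m_1$. By invariance under conjugation, $f_v$ is a well-defined function of $m_1\in\QQ_v^*$. Multiplying $m_1$ by $y^N$ does not change the map to $\Pi(N,K)$. It changes $\epsilon$ by the cup product of the Kummer class of $y$ with the character $-N\psi$. Thus $f_\infty$ is independent of $\pi$. For finite $v$ we obtain
$$f_v(m_1y^N)=\vartheta_v(y)f_v(m_1)\qquad(y\in\ZZ_v^*),$$
where the character $\vartheta_v$ is tame for $v\notin S$ and has bounded conductor for $v\in S$. So $f_v$ is a combination of the at most $2N$ characters $\chi$ of $\ZZ_v^*$ with $\chi^N=\vartheta_v$, evaluated at $\pi$, with coefficients of modulus at most $1$.

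\medskip

Now take $v=\pi$. Fix a finite group $Q'$ surjecting onto $Q$ on which $r=d\psi_0$ and $c'=d\eta_0$, with the same coefficients. Then $u_0=-\kappa_1\cup\psi_0+\eta_0+u$ is a primitive of $c_\alpha$ on $\mu_N\rtimes Q'$. As $\phi$ is unramified at $\pi$, we can lift it to $Q'$ by a fixed set-theoretic section. On $G_\pi$, the cochain $\epsilon$ differs from the pull-back of $u_0$ by
$$-\phi_\m^*\kappa_1\cup(\psi-\psi_0)+(\eta-\eta_0).$$
Here $\eta-\eta_0$ is an unramified cocycle and $\psi-\psi_0$ is an unramified character. Since $\pi\parallel m_1$, the invariant of this difference is $\pm(\psi-\psi_0)(\Fr_\pi)$.

Choose $\Fr_\pi$ to fix the chosen $N$th root of $\pi$, and apply Lemma~\ref{tame} to $u_0$. After enlarging $K$ independently of $\m'$, we find that the product of $f_\pi$ and the factor of $Z$ at $\pi$ is $f(\Fr_\pi)$, where
$$f(\gamma)=e(\pm\psi(\gamma))\,g(\phi_{\m'}(\gamma))$$
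and $g$ is a fixed function on $\Pi(N,K)$ with $|g|\leq1$. This holds for every place above $\pi$, so we may replace $f$ by its average over conjugacy classes.

\medskip

Let $V$ be the space of functions $\gamma\mapsto e(\pm\psi(\gamma))h(\phi_{\m'}(\gamma))$ on $G_\QQ$, as $h$ varies. It is stable under right translation, since $d\psi=\phi^*r$, and it is attached to $\m'$. The class average of $f$ is a bounded combination of the traces of its constituents.

We claim that $V$ has no one-dimensional constituent. Otherwise $\psi$ would differ from a character of $G_\QQ$ by a function of $\phi_{\m'}$ with values in $\RR/\ZZ$, and $r$ would be a coboundary on the image of $\phi_{\m'}$. This image is $\mu_N\rtimes Q$ if $m_1'>1$, and $Q$ if $m_1'=1$. In either case we contradict the non-vanishing of $r$ in $H^2(Q,\QQ/\ZZ)=H^2(Q,\RR/\ZZ)$.

Thus, as a function of $\pi$, the summand $Z(\m)\prod_vf_v$ is a combination of traces of constituents of the $V\otimes\chi$, for Dirichlet characters $\chi$. None of these has dimension $1$, and Corollary~\ref{cancel} applies. Hence $N_2(\M)$ is negligible. Together with \eqref{split} and \S\ref{s:N1}, this proves Proposition~\ref{boxes}(ii).

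\section{Study of $\NBr(P)$}

Every vector of non-zero integers can be written uniquely as
$$\ba=\ba^*\,\mathbf{x}^d\prod_{p\notin S_0}p^{\lambda_p},\qquad \mathbf{x}\in\NN^n,\quad\lambda_p\in\{0,\dots,d-1\}^n,$$
where the coordinates of $\ba^*$ are free of $d$th powers and composed of primes in $S_0$. There are finitely many $\ba^*$, and we fix their roots once and for all. The group $D=\Delta_\ba$ is generated by $\Delta_{\ba^*}$ and the $\mu_d^{\lambda_p}$.

Suppose that $X_\ba(\mathbb{A}_\QQ)\neq\emptyset$. For $\lambda\neq0$ and a shape $s$, let $n(\lambda,s)$ be the number of $p\notin S_0$ with $\lambda_p=\lambda$ and $s_p(\ba)=s$. A sum of at least $|\cB|$ copies of $s$ is the subgroup generated by $s$. So the set $T=\sum_vs_v(\ba)$ is determined by the shapes at $S_0$ and the numbers $\min(n(\lambda,s),|\cB|)$. Let $H$ be its stabiliser. We divide the $\ba$ into finitely many \emph{classes} by fixing these data, together with $\ba^*$, $D$ and $\tau(\ba)$ modulo $H$. By \eqref{omega}, either all members of a class have a Brauer--Manin obstruction, or none has.

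We parametrise a non-empty class by variables $y_1,\dots,y_k$, each with a vector $h_i$ and a density $\theta_i$.
\begin{itemize}
\item If $n(\lambda,s)\geq|\cB|$, we take the product of the corresponding primes. It has $h_i=\lambda$ and a density $\theta_i>0$ as in Proposition~\ref{boxes}.
\item If $n(\lambda,s)<|\cB|$, we take each of these primes as a prime variable, with $h_i=\lambda$ and $\theta_i=0$.
\item We take each $x_j$, with $\theta_i=1$ and $h_i$ equal to $d$ times the $j$th basis vector.
\end{itemize}
Every member of the class arises the same number of times. Let $\Phi$ be the face of the polytope $\{\bu\in\RR_{\geq0}^k:\sum u_ih_i\leq(1,\dots,1)\}$ on which $\sum u_i$ is largest. For a non-empty face $\Psi\subset\Phi$, put
$$b(\Psi)=\dim\Psi+\sum_{i:\ u_i\not\equiv0\text{ on }\Psi}(\theta_i-1).$$
The exponents of the class are
\begin{equation}\label{exponents}
\begin{gathered}
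\fa=\sum_iu_i\quad(\bu\in\Phi),\qquad\fb=\max_\Psi b(\Psi),\\
\fc=\max\{j:\ \text{there are faces }\Psi_0\subsetneq\dots\subsetneq\Psi_j\text{ with all }b(\Psi_l)=\fb\}.
\end{gathered}
\end{equation}
Theorem~\ref{main} follows from the next result, on taking the lexicographically largest triple among the relevant classes.

\begin{prop}\label{class}
The number of $\ba$ with $|a_j|\leq P$ in a non-empty class is asymptotic to $CP^\fa(\log P)^\fb(\log\log P)^\fc$, for some $C>0$.
\end{prop}

We shall use a consequence of the theorem of Comte, Lion and Rolin \cite{CLR}. If $f(L,\bu)\geq0$ is semi-algebraic and $\int f(L,\bu)\,d\bu$ is finite, then this integral either vanishes for all large $L$ or is asymptotic to $cL^{b}(\log L)^{j}$, for some $c>0$, $b\in\QQ$ and $j\in\ZZ_{\geq0}$. Put
$$\varpi(\bu)=\prod_i(1+u_i)^{\theta_i-1},\qquad V(L)=\int_{L\Phi}\varpi,$$
the integral being taken in the affine span of $L\Phi$.

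\begin{lemma}\label{face}
We have $V(L)\sim cL^\fb(\log L)^\fc$ with $c>0$. If $\ve>0$ is small enough, then for all $i$ and $U\geq1$,
$$\int_{\substack{\bu\in L\Phi\\U\leq1+u_i\leq(\log L)^7}}(1+u_i)^\ve\varpi\ \ll\ \big(U^{-\ve}+(\log L)^{-1/2}\big)V(L).$$
\end{lemma}

\begin{proof}
Subdivide $\Phi$ barycentrically. A simplex corresponds to a flag $\Psi_0\subset\dots\subset\Psi_r=\Phi$, with barycentres $\mathbf{v}_l$. Write $\bu=\sum(T_l-T_{l+1})\mathbf{v}_l$, where $L=T_0\geq\dots\geq T_{r+1}=0$. Unless $u_i$ vanishes on $\Phi$, we have $u_i\asymp T_{l(i)}$, where $l(i)$ is the least $l$ such that $u_i\not\equiv0$ on $\Psi_l$. Decompose dyadically, with $1+T_l\asymp2^{g_l+\dots+g_r}$. The integral over the simplex has the order of
$$\sum_{g_0+\dots+g_r=\lfloor\log_2L\rfloor}2^{\,g_0b(\Psi_0)+\dots+g_rb(\Psi_r)}.$$
Hence $V(L)\asymp L^\fb(\log L)^\fc$, and \cite{CLR} gives the asymptotic formula.

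In the second assertion we may suppose that $l=l(i)$ is defined and positive. If $b(\Psi_{l'})<\fb$ for all $l'\geq l$, the sums over $g_l,\dots,g_r$ converge geometrically and we save $U^{\ve}$. Otherwise at most $\fc$ of the numbers $b(\Psi_0),\dots,b(\Psi_{l-1})$ equal $\fb$. We then save a factor $\log L$, while the sums over $g_l,\dots,g_r$ cost $O((\log L)^{8\ve})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{class}]
Put $u_i=\log y_i$. We must count the admissible $\mathbf{y}$ for which $\bu$ lies in
$$R_L=\Big\{\bu\in\RR^k_{\geq0}:\ \sum_iu_ih_{ij}\leq L-\log|a^*_j|\ \text{ for all }j\Big\}.$$
A point of $R_{L+O(1)}$ with $\sum u_i\geq\fa L-t$, where $t\geq1$, lies within $O(t)$ of $L\Phi$. Over such a distance, $\varpi$ changes by a factor $O(t^{O(1)})$. For $\mathcal E\subset R_{L+O(1)}$ we deduce that
\begin{equation}\label{tube}
\int_{\mathcal E}\exp\Big(\sum u_i\Big)\varpi(\bu)\,d\bu\ll P^\fa\sum_{t\geq1}t^{O(1)}\exp(-t)\int_{\substack{\bu\in L\Phi\\ \operatorname{dist}(\bu,\mathcal E)\ll t}}\varpi,
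\end{equation}
and likewise with $(1+u_i)^\ve\varpi$ in place of $\varpi$.

Let $L_1=(\log L)^6$ and let $U$ be a large constant. Consider first the $\mathbf{y}$ for which some $u_i$ lies in $[U,L_1]$, and take the largest such $u_i$. We cover the region by unit cubes and apply Proposition~\ref{boxes}(i), then \eqref{tube} and Lemma~\ref{face}. The number of these $\mathbf{y}$ is
\begin{equation}\label{middle}
\ll\big(U^{-\ve}+(\log L)^{-1/2}\big)P^\fa V(L).
\end{equation}

For the remaining $\mathbf{y}$, let $J=\{j:u_j<U\}$ and let $I$ be its complement. There are finitely many possibilities for $\mathbf{y}_J$. Fix one that occurs in the class, and absorb it into $\ba^*$ and $S$. The densities $\theta_i$ for $i\in I$ do not change, since the square-free variables that we have fixed exceed $1$ and so generate Kummer extensions of full degree. Proposition~\ref{boxes}(ii) now applies. The condition that a large non-prime variable has at least $|\cB|$ prime factors may be ignored: the excluded values carry weight $\ll2^{-\omega(y_i)}$, and \S\ref{s:N1} with $g_i=z_i/2$ shows that they contribute $o(\cV(\M))$.

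By differencing, the number of points in a cube of fixed size in the region $u_i\geq L_1$ $(i\in I)$ is asymptotic to $C(\mathbf{y}_J)$ times its measure, where $C(\mathbf{y}_J)>0$ and the measure is $\exp(\sum u_i)\varpi(\bu)\,d\bu_I$. Let $G(L,U')$ be the measure of the set
$$\{\bu_I:\ \bu\in R_L,\ u_i\geq U'\text{ for }i\in I\}.$$
For fixed $U'$ we have
$$G(L,U')=P^\fa\int_0^\infty\exp(-t)V(L,t)\,dt,$$
where $V(L,t)$ is the integral of $\varpi$ over the part of this set on which $\sum u_i\geq\fa L-t$. As in \eqref{tube}, we have $V(L,t)\ll(1+t)^{O(1)}V(L)$. By \cite{CLR}, the ratio $V(L,t)/V(L)$ converges for each $t$. So $G(L,U')/P^\fa V(L)$ converges, by dominated convergence. Also $G(L,U')-G(L,L_1+O(1))$ is bounded as in \eqref{middle}, with $U'$ in place of $U$. Hence $G(L,L_1+O(1))/P^\fa V(L)$ converges as well.

Replacing $L$ by $L+O(\delta)$ in $G$ multiplies this limit by $1+O(\delta)$. Approximating the region by cubes of side $\delta$ and letting $\delta\to0$, we see that the contribution of $\mathbf{y}_J$, divided by $P^\fa V(L)$, converges. On letting $U\to\infty$ in \eqref{middle}, the same follows for the whole class.

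It remains to show that the limit is positive. Take a member $\mathbf{y}^0$ of the class and a large constant $c_0$. By Lemma~\ref{face}, there are $U$ and $J$ such that, for a sequence of $L\to\infty$, the integral of $\varpi$ over
$$\{\bu\in(L-c_0)\Phi:\ u_j\leq U\ (j\in J),\ u_i\geq L_1\ (i\in I)\}$$
is $\gg V(L)$. For $\bu$ in this set and $\mathbf{v}\in[0,1]^I$, the point $(\log\mathbf{y}_J^0,\bu_I+\mathbf{v})$ lies in $R_L$, and it determines $\bu$ up to $O(1)$. Thus $G(L,L_1)\gg P^\fa V(L)$ for $\mathbf{y}_J=\mathbf{y}_J^0$, and the limit is positive.
\end{proof}

\section{Torsors under tori}

\begin{proof}[Proof of Corollary~\ref{tori}]
For suitable $d$, the torus $\mathcal T$ is split by the $d$th power map of $\GG_m^n$ over a number field. This cover has trivial Picard group, so the class of $Y$ is killed by some integer $N$ and comes from $H^1(\GG_m^n,\mathcal T[N])$. After enlarging $d$, we obtain an action of $\Delta$ on a split torus by automorphisms and translations, whose twists are the $Y_\ba$. Let $X$ be a smooth equivariant compactification. It is geometrically rational. By Sansuc \cite[Cor.~8.7]{Sansuc}, the variety $Y_\ba$ violates the Hasse principle exactly when $X_\ba$ has a Brauer--Manin obstruction. Theorem~\ref{main} now applies.
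\end{proof}

\begin{proof}[Proof of Theorem~\ref{norm}]
Here $n=r+1$ and $d=2^r$. Let $G=\FF_2^r$, with basis $e_1,\dots,e_r$. We take for $X$ a smooth projective $G$-equivariant toric compactification of the torus $\prod_{g\in G}x_g=1$. The group $G$ permutes the coordinates and the last copy of $\mu_d$ scales them. For $D=\Delta$, we have $\cB=H^1(G,\Pic\bar X)=H^3(G,\ZZ)$ by \cite{CTS}, and this is the group of alternating forms on $G$. By local duality for tori, the shapes are subgroups. Moreover, $\alpha\in\cB$ annihilates $s_v$ exactly when it vanishes on the decomposition group at $v$.

Suppose that a large prime $p$ exactly divides one coefficient and no other. If $p\parallel c$, then $c$ is a local norm exactly when $p$ splits completely in $E$. This has density $2^{-r}$. If $p\parallel a_i$, then $c$ is a local norm exactly when $(\frac cp)=1$. The decomposition group is generated by $e_i$ and an element that is equidistributed in $G/\langle e_i\rangle$, independently of $(\frac cp)$. So local solubility together with the vanishing of $\alpha$ has density $1/2$ if $e_i$ lies in the radical of $\alpha$, and $1/4$ otherwise. If $\alpha\neq0$, at least two of the $e_i$ lie outside the radical.

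A class has $\fa=n$ exactly when every basis vector of $\ZZ^n$ occurs among its $h_i$. In that case $D=\Delta$ and $\Phi$ is a product of simplices. Then $\fb=\sum_j(\delta_j-1)$, where $\delta_j$ is the sum of the $\theta_i$ for which $h_i$ is the $j$th basis vector. If the class is obstructed, some $\alpha\neq0$ annihilates all its shapes. Therefore
$$-\fb\geq2\cdot\frac34+(r-2)\cdot\frac12+(1-2^{-r})=\frac{r+3}2-2^{-r}.$$
If equality holds, then no prime variable has a basis vector as its $h_i$, and so $\fc=0$.

To see that equality occurs, let $\alpha$ be the non-zero form pulled back from the quotient of $G$ given by the first two coordinates. The number $25$ is everywhere a local norm from $\QQ(\sqrt{13},\sqrt{17})$, but not a global norm \cite[Exercise~5]{CF}. By Sansuc's theorem and functoriality under the norm map, $\alpha$ obstructs the Hasse principle for $\ba^*=(13,17,1,\dots,1,25)$. We apply Proposition~\ref{boxes}(ii) with $D=\Delta$, $H=\alpha^\perp$ and $\m^0=(1,\dots,1)$. We take one variable for each pair consisting of a basis vector and a shape $s\subset H$ of positive density. This produces obstructed vectors in which every variable has at least $|\cB|$ prime factors. Their class attains equality, and Proposition~\ref{class} completes the proof.
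\end{proof}

\end{document}
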